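\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Mcal{\mathcal{M}}
\newcommand\Zcal{\mathcal{Z}}
\newcommand\re{\operatorname{Re}}
\newcommand\wh{\widehat}
\newcommand\di{\partial}

\begin{document}

\begin{center}
{\bf\Large The inverse problem for the Carlson--Griffiths defect relation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\ \
We determine the possible deficiencies and ramification indices of a nondegenerate holomorphic map $\C^n\to\CP^n$ along a finite or countable family of smooth hypersurfaces with normal crossings. The first main theorem and the Carlson--Griffiths defect relation are the only restrictions. The same holds for maps of maximal rank from $\C^p$, $p\ge n$, to any $n$-dimensional Fano manifold with Picard number one.

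\smallskip
\noindent{\bf Keywords}\ \ Nevanlinna theory, defect relation, inverse problem, Oka manifold, Mergelyan's theorem, rational curve

\smallskip
\noindent{\bf MSC (2020):}\ \ 32H30, 32Q56, 30D35, 14J45}
\end{quote}

\section{Introduction}\label{sec:intro}

This paper applies holomorphic approximation of manifold-valued maps to value distribution theory in several variables. It concerns two classical results: D.~Drasin's solution \cite{Drasin} of the inverse problem for meromorphic functions, and the defect relation of J.~Carlson and P.~Griffiths \cite{CG}. We prove the converse of the second, and so extend the first to equidimensional maps.

Let $Y$ be a Fano manifold of dimension $n$ with Picard number one. Let $L$ be the ample generator of its Picard group, and write $-K_Y=\iota L$. A hypersurface has {\em degree} $d$ if it belongs to $|dL|$. The basic example is $Y=\CP^n$, where $\iota=n+1$. A holomorphic map into $Y$ has {\em rank $n$} if its differential is surjective at some point. For such a map $f\colon\C^p\to Y$ and a hypersurface $D$ of degree $d$, the {\em deficiency} and the {\em ramification index} are
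\[
 \delta_f(D)=\liminf_{r\to\infty}\frac{m_f(r,D)}{d\,T_f(r)},\qquad
 \theta_f(D)=\liminf_{r\to\infty}\frac{N_f(r,D)-\overline N_f(r,D)}{d\,T_f(r)}.
\]
(The notation is recalled in Sect.~\ref{sec:prelim}.) The first main theorem gives $\delta_f(D)+\theta_f(D)\le1$. If $D_1,D_2,\ldots$ are distinct smooth hypersurfaces of degrees $d_j$, any finitely many of which have normal crossings, then
\begin{equation}\label{eq:CG}
 \sum_j d_j\bigl(\delta_f(D_j)+\theta_f(D_j)\bigr)\le\iota .
\end{equation}
This is the Carlson--Griffiths defect relation. See \cite{CG} for $p=n$, P.~Griffiths and J.~King \cite{GK} for $p\ge n$, and F.~Sakai \cite{Sakai} or \cite[Chap.~3]{NW} for the form with ramification. For $p=n=1$ it is Nevanlinna's relation, and Drasin proved in 1977 that in this case there are no further restrictions.

The following theorem is proved in Sect.~\ref{sec:proof}.

\begin{theorem}\label{th:main}
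Let $Y$ be $\CP^n$ or any other Fano manifold of dimension $n\ge2$ with Picard number one, and let $p\ge n$. Let $D_1,D_2,\ldots$ be a finite or infinite sequence of distinct smooth hypersurfaces in $Y$ of degrees $d_j$, any finitely many of which have normal crossings. For numbers $\delta_j,\theta_j\ge0$ the following are equivalent.
\begin{itemize}
\item[\rm(a)] There is a holomorphic map $f\colon\C^p\to Y$ of rank $n$ with $\delta_f(D_j)=\delta_j$ and $\theta_f(D_j)=\theta_j$ for all $j$.
\item[\rm(b)] We have $\delta_j+\theta_j\le1$ for all $j$, and $\sum_jd_j(\delta_j+\theta_j)\le\iota$.
\end{itemize}
If {\rm(b)} holds, $f$ may be chosen to approximate, uniformly on a closed ball centred at the origin, any given holomorphic map of rank $n$ from a neighbourhood of that ball to $Y$.
\end{theorem}

In particular, the Carlson--Griffiths bound is attained for every smooth hypersurface in projective space.

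\begin{corollary}\label{cor:one}
Let $D\subset\CP^n$, $n\ge2$, be a smooth hypersurface of degree $d$. The deficiencies $\delta_f(D)$ of holomorphic maps $f\colon\C^n\to\CP^n$ of rank $n$ fill the interval $[0,\min\{1,(n+1)/d\}]$.
\end{corollary}

The earlier results that we know of concern special values. The map $[1:e^{z_1}:\cdots:e^{z_n}]$ gives equality in \eqref{eq:CG} for the coordinate hyperplanes. G.~Buzzard and S.~Lu \cite{BL} constructed maps $\C^2\to\CP^2$ of rank two omitting a smooth cubic. Recently, S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang and S.-Y.~Xie \cite{ADGWX} proved that the complement of a smooth hypersurface of degree $d\le n+1$ in $\CP^n$ is an Oka manifold. This gives the value $1$ in Corollary~\ref{cor:one} for such $d$. For an arbitrary hypersurface in $\CP^n$, Y.~Aihara and S.~Mori \cite{AM} constructed holomorphic curves, and meromorphic maps from $\C^p$, whose deficiency lies strictly between $0$ and $1$. To our knowledge it was not known whether the value $(n+1)/d$ is attained for a general hypersurface of degree $d>n+1$ when $n\ge2$.

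Drasin's proof uses quasiconformal maps and the uniformisation of surfaces, and has no evident counterpart in several variables. We use instead the scheme by which F.~Forstneri\v c \cite{F19}, following J.-P.~Rosay and W.~Rudin \cite{RR}, proved Arakelian's theorem for manifold-valued maps. It alternates two operations: a Mergelyan approximation on a compact set, and a gluing of sprays in which the error is removed by the Cauchy--Green operator with sup-norm bounds. The pieces that we glue in are sprays of rational curves which have the highest possible contact with the hypersurfaces at two points.

The difficulty is that deficiencies are lower limits, so every large radius must be controlled, whereas approximation on a ball gives no control just outside it. We therefore make the approximating map almost constant on several caps which {\em touch} the ball. The curves glued into these caps then dominate the value distribution before the uncontrolled part has had room to grow.

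Two further ideas are borrowed. Adding up rapidly growing functions concentrated in different directions goes back to W.~Fuchs and W.~Hayman \cite{FH}. Substituting a scalar function, small on the overlap, into a local family of entire curves is a device of \cite{OAI,ADGWX}, used there to prove approximation theorems.

We quote two theorems from the preprint \cite{ADGWX}; they are stated in Sect.~\ref{sec:prelim}. Neither is needed when $Y=\CP^n$ and all $\theta_j$ vanish. In particular, Corollary~\ref{cor:one} depends only on classical results.

\section{Preliminaries}\label{sec:prelim}

We write points of $\C^p$ as $Z=(z,z')\in\C\times\C^{p-1}$ and set $B_R=\{|Z|\le R\}$. Let $\sigma_r$ be the rotation invariant probability measure on the sphere $|Z|=r$, and put $M(r,v)=\int v\,d\sigma_r$. For a function $h\not\equiv0$ holomorphic near $B_R$ let
\[
 N(r,h)=M(r,\log|h|)-M(1,\log|h|),\qquad 1\le r\le R.
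\]
By Jensen's formula this is the counting function of the zero divisor of $h$. It is nonnegative, nondecreasing and continuous in $r$, and additive in the divisor. If $h_\nu\to h$ locally uniformly on $\{|Z|<R\}$, then $N(r,h_\nu)\to N(r,h)$ locally uniformly for $1\le r<R$. Indeed, $\log|h_\nu|\to\log|h|$ in $L^1_{\rm loc}$, and the spherical means are monotone in $r$.

Let $\pi\colon\wh Y\to Y$ be the bundle $L^{-1}$ with its zero section removed. For $Y=\CP^n$ this is $\C^{n+1}\setminus\{0\}$. Choose a Hermitian norm on $L^{-1}$ such that $\log|y|$ is plurisubharmonic on $\wh Y$. Each $D_j$ is defined by a holomorphic function $Q_j$ on $\wh Y$, homogeneous of degree $d_j$, which we scale so that
\[
 \lambda_j(y)=\log\bigl(|y|^{d_j}/|Q_j(y)|\bigr)\ge0 .
\]
A holomorphic map $f$ of rank $n$ from a ball, or from $\C^p$, to $Y$ has a holomorphic lift $y$ to $\wh Y$. Its Nevanlinna functions are
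\begin{gather*}
 T_f(r)=M(r,\log|y|)-M(1,\log|y|),\\
 m_f(r,D_j)=M(r,\lambda_j\circ y),\qquad N_f(r,D_j)=N(r,Q_j\circ y),
\end{gather*}
and $\overline N_f(r,D_j)$ is the counting function of the reduced divisor of $Q_j\circ y$. Thus $m_f+N_f-d_jT_f$ is constant in $r$, and $m_f$ is continuous in $r$.

A complex manifold $X$ is {\em Oka} if every holomorphic map to $X$ from a neighbourhood of a compact convex set in a Euclidean space $\C^k$ is a uniform limit on that set of entire maps $\C^k\to X$. Homogeneous manifolds are Oka. The property is inherited by products, and by holomorphic fibre bundles with Oka base and Oka fibre \cite[Chap.~5]{Fbook}.

\begin{theorem}[An, Du, Guo, Wang and Xie \cite{ADGWX}]\label{th:ADGWX}
{\rm(i)} Every Fano manifold is Oka.
{\rm(ii)} If $X$ is a connected complex manifold and $X\setminus A$ is Oka for some proper closed complex analytic subset $A$, then $X$ is Oka.
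\end{theorem}

Multiple zeros are destroyed by approximation. To preserve them, we make a factorisation of $Q_j\circ y$ part of the map.

\begin{definition}\label{def:XI}
Let $I$ be a finite set, possibly empty. Suppose that to each $i\in I$ are assigned a hypersurface $D_{j(i)}$ and an integer $k_i\ge2$. Put $J=j(I)$ and
\[
 X_I=\Bigl\{(y,h,u)\in\wh Y\times\C^I\times\C^J:\
 Q_j(y)=u_j\prod_{j(i)=j}h_i^{k_i}\ \text{ for all } j\in J\Bigr\}.
\]
\end{definition}

If $I\subset I'$, we embed $X_I$ in $X_{I'}$ by setting the new $h_i$ equal to $1$ and the new $u_j$ equal to $Q_j(y)$. This embedding has a holomorphic left inverse $X_{I'}\to X_I$, which absorbs the new factors into the $u_j$ and forgets the new coordinates.

\begin{lemma}\label{lem:Oka}
$X_I$ is an Oka manifold.
\end{lemma}

\begin{proof}
At a point where $Q_j(y)\neq0$, the $j$-th equation has nonzero derivative in $u_j$, a variable which occurs in no other equation. The differentials of those $Q_j$ which vanish at $y$ are independent, by the normal crossing hypothesis. Hence $X_I$ is smooth of pure dimension $n+1+|I|$.

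Consider the locus where the product $\prod_{j(i)=j}h_i$ vanishes for exactly $a\ge1$ values of $j$. Its dimension is at most $(n+1-a)+(|I|-a)+a<\dim X_I$. So the set where all $h_i\ne0$ is dense. It is isomorphic to $\wh Y\times(\C^*)^I$, which is connected and Oka by Theorem~\ref{th:ADGWX}(i). Now apply Theorem~\ref{th:ADGWX}(ii).
\end{proof}

Let $F=(y,h,u)$ be a holomorphic map from a neighbourhood of $B_R$ to $X_I$. We say that $F$ has rank $n$ if $f=\pi\circ y$ does; then no $h_i$ vanishes identically. We write $T(r,F)=T_f(r)$, $m_j(r,F)=m_f(r,D_j)$, and
\[
 \Theta_j(r,F)=\sum_{j(i)=j}(k_i-1)N(r,h_i).
\]
These quantities do not change under the embedding $X_I\subset X_{I'}$. Comparing multiplicities along each component of $f^{-1}(D_j)$ gives
\begin{equation}\label{eq:Theta}
 \Theta_j(r,F)\le N_f(r,D_j)-\overline N_f(r,D_j).
\end{equation}

\begin{lemma}\label{lem:lsc}
Give the set of holomorphic maps from neighbourhoods of $B_R$ to $X_I$ the topology of uniform convergence on $B_R$. The maps of rank $n$ form an open subset. For such maps and $r\in[1,R]$, the function $T$ is continuous in $(r,F)$, and $m_j$ and $\Theta_j$ are lower semicontinuous in $(r,F)$.
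\end{lemma}

\begin{proof}
The assertions about the rank and about $T$ are clear, and the one about $m_j$ is Fatou's lemma. Consider $N(r,h)$ near a point $(r_0,h_0)$. If $r_0=1$, then $N(r,h)\ge0=N(r_0,h_0)$. Otherwise choose $r'\in(1,r_0)$ with $N(r',h_0)$ close to $N(r_0,h_0)$. Then $N(r,h)\ge N(r',h)$ for $r\ge r'$, and $N(r',h)\to N(r',h_0)$ as $h\to h_0$.
\end{proof}

\section{Approximation and gluing on caps touching a ball}\label{sec:gluing}

Fix an integer $q\ge3$ and radii $0<R<R_1$ with $R_1\cos(\pi/q)<R$. Put $\omega_l=e^{2\pi\sqrt{-1}\,l/q}$ for $l=1,\ldots,q$, and
\[
 P=\{|z|\le R_1,\ |z'|\le R_1\},\qquad
 C_l(a)=\{Z\in P:\re(\bar\omega_lz)\ge a\}.
\]
The caps $C_l(a)$ are pairwise disjoint when $a>R_1\cos(\pi/q)$. The cap $C_l(R)$ meets $B_R$ in the single point $Z_l=(R\omega_l,0)$.

\begin{lemma}\label{lem:approx}
Let $X$ be an Oka manifold, $F_0$ a holomorphic map from a neighbourhood of $B_R$ to $X$, and $W_l$ an open neighbourhood of $F_0(Z_l)$ for each $l$. Then $F_0$ is a uniform limit on $B_R$ of holomorphic maps $F\colon\C^p\to X$ with $F(C_l(R))\subset W_l$ for all $l$.
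\end{lemma}

\begin{proof}
Since $X$ is Oka, we may assume that $F_0$ is entire. It suffices to find a polynomial map $\Psi\colon\C^p\to\C^p$ which is arbitrarily close to the identity on $B_R$ and to the constant $Z_l$ on $C_l(R)$. We can then take $F=F_0\circ\Psi$.

Let $K\subset\C$ be the union of the disc $|z|\le R$ and the projections $\Sigma_l$ of the caps $C_l(R)$ to the $z$-plane. The circular segments $\Sigma_l$ are disjoint and each touches the disc at one point, so $\C\setminus K$ is connected. Define $\psi_1(z)=z$ on the disc and $\psi_1=R\omega_l$ on $\Sigma_l$. Define $\psi_2=0$ on each $\Sigma_l$, and
\[
 \psi_2(z)=\prod_{l=1}^q\Bigl(1-\Bigl(\frac{1+\bar\omega_lz/R}{2}\Bigr)^{k}\Bigr)
 \quad\text{for } |z|\le R.
\]
Both functions are continuous on $K$ and holomorphic in its interior.

On the closed disc, $|\psi_2|\le2^q$, and as $k\to\infty$ we have $\psi_2\to1$ locally uniformly off the points $R\omega_l$. On $B_R$ we have $|z'|^2\le R^2-|z|^2$. Hence $\psi_2(z)z'\to z'$ uniformly on $B_R$. Fix a large $k$. By Mergelyan's theorem, approximate $\psi_1,\psi_2$ on $K$ by polynomials $\tilde\psi_1,\tilde\psi_2$, and set $\Psi(Z)=(\tilde\psi_1(z),\tilde\psi_2(z)z')$.
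\end{proof}

The next lemma is a variant of the gluing in \cite[Sect.~3]{F19}, with $z'$ as a parameter. Given constants $0<c_l\le1$, put
\begin{equation}\label{eq:phi}
 \varphi_{l,\nu}(z)=c_l\,\nu^{-1}\exp\bigl(\nu(\bar\omega_lz-R)\bigr),\qquad \nu=1,2,\ldots.
\end{equation}

\begin{lemma}\label{lem:glue}
Let $X$ be a complex manifold and $W_l\subset X$ open sets. Let $F\colon\C^p\to X$ and $G_l\colon\C\times W_l\to X$ be holomorphic maps with $F(C_l(R))\subset W_l$ and $G_l(0,x)=x$. There exist $\eta>0$ and smooth functions $\chi_l(z)\in[0,1]$, equal to $1$ on $C_l(R-\eta)$ and to $0$ off $C_l(R-2\eta)$, with the following property.

For all large $\nu$ there are continuous maps $E_\nu\colon\mathring P\to X$, converging uniformly to $F$, such that the map
\[
 F_\nu=\begin{cases}
 G_l(\chi_l\varphi_{l,\nu},E_\nu)&\text{on } C_l(R-2\eta),\ \ l=1,\ldots,q,\\
 E_\nu&\text{elsewhere}
 \end{cases}
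\]
is holomorphic on $\mathring P$.
\end{lemma}

\begin{proof}
Choose $\eta$ so that the caps $C_l(R-3\eta)$ are disjoint and $F(C_l(R-3\eta))\subset W_l$, and choose the $\chi_l$ as stated.

There is a holomorphic spray $S(Z,w)\in X$, defined for $Z$ near $P$ and $w$ near $0\in\C^{\dim X}$, such that $S(Z,0)=F(Z)$ and each $S(Z,\cdot)$ is biholomorphic onto its image. To construct it, note that $F^*TX$ is holomorphically trivial. Extend a frame to vertical holomorphic vector fields on a Stein neighbourhood of the graph of $F$ (see \cite{Siu}), and compose their flows.

For $Z$ near $C_l(R-3\eta)$ and small $v,w$ we can write
\[
 G_l(v,S(Z,w))=S(Z,\gamma_l(Z,v,w)),\qquad \gamma_l(Z,0,w)=w,
\]
with $\gamma_l$ holomorphic. Choose $\epsilon>0$ so that $V_l=-(\di_w\gamma_l)^{-1}\di_v\gamma_l$ is holomorphic, bounded and Lipschitz for $Z\in C_l(R-3\eta)$ and $|v|,|w|\le\epsilon$. Let $\mathcal T$ be the Cauchy--Green operator of the disc $|z|<R_1$, acting in the variable $z$. Consider the equation
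\begin{equation}\label{eq:fixed}
 w=\mathcal T\Bigl(\sum_l V_l(Z,\chi_l\varphi_{l,\nu},w)\,\varphi_{l,\nu}\,\frac{\di\chi_l}{\di\bar z}\Bigr)
\end{equation}
in the Banach space of bounded continuous maps on $\mathring P$ which are holomorphic in $z'$. The operator $\mathcal T$ is bounded on this space, and $|\varphi_{l,\nu}|\le e^{-\nu\eta}$ wherever $d\chi_l\ne0$. So for large $\nu$ the right side of \eqref{eq:fixed} is a contraction of the ball $\|w\|\le\epsilon$. Its fixed point satisfies $\|w_\nu\|=O(e^{-\nu\eta})$. Put $E_\nu(Z)=S(Z,w_\nu(Z))$.

The map $F_\nu$ is continuous, and holomorphic in $z'$. Off the supports of the $d\chi_l$, the function $w_\nu$ is holomorphic in $z$, and hence so is $F_\nu$. Near the support of $d\chi_l$ we have $F_\nu=S(Z,\gamma_l(Z,\chi_l\varphi_{l,\nu},w_\nu))$. Since $w_\nu(\cdot,z')$ is of class $W^{1,s}_{\rm loc}$ for all $s<\infty$, the chain rule and \eqref{eq:fixed} give
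\[
 \frac{\di}{\di\bar z}\,\gamma_l(Z,\chi_l\varphi_{l,\nu},w_\nu)
 =\di_v\gamma_l\cdot\varphi_{l,\nu}\frac{\di\chi_l}{\di\bar z}
 +\di_w\gamma_l\cdot\frac{\di w_\nu}{\di\bar z}=0 .
\]
By Weyl's lemma $F_\nu$ is holomorphic in $z$ there as well.
\end{proof}

\section{Rational curves with prescribed contact}\label{sec:curves}

The degree of a morphism $g\colon\CP^1\to Y$ is $\deg g^*L$. By Mori's theorem, $Y$ is covered by rational curves (see \cite[Chaps.~II and V]{Kollar}). Let $e\ge1$ be the least degree for which such curves cover a Zariski dense set. For $Y=\CP^n$ we have $e=1$.

We shall use the following observation. In any irreducible family of degree $e$ morphisms which covers a dense set, there is a germ $B$ of dimension $n-1$ such that the evaluation map $\Phi\colon\CP^1\times B\to Y$ is locally biholomorphic at some point of the central fibre. The Jacobian of $\Phi$ restricts on that fibre to
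\begin{equation}\label{eq:Jac}
 \text{a nonzero section of a line bundle of degree } \iota e-2 \text{ on } \CP^1.
\end{equation}
In particular, $\iota e\ge2$.

For $\CP^n$, the next lemma is a form of the classical construction of tangent lines by polar equations; compare \cite{ADGWX}. For other $Y$ we add Mori's bend and break argument.

\begin{lemma}\label{lem:contact}
Let $D=\sum D_j$ be a finite sum of smooth hypersurfaces of degrees $d_j$ with normal crossings. Let $\alpha=(\alpha_j)$ and $\beta=(\beta_j)$ be nonzero vectors of nonnegative integers with
\[
 \alpha_j+\beta_j\le ed_j,\qquad \sum_j(\alpha_j+\beta_j)=\iota e .
\]
Then every point of some nonempty Zariski open subset of $Y\setminus D$ has a neighbourhood $U$ and a holomorphic map $\gamma\colon\CP^1\times U\to Y$ such that, for all $x\in U$, the curve $\gamma(\cdot,x)$ has degree $e$ and
\[
 \gamma(1,x)=x,\qquad \gamma(\cdot,x)^*D_j\ge\alpha_j[0]+\beta_j[\infty]\quad\text{for all } j .
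\]
\end{lemma}

\begin{proof}
A general point $x\in Y\setminus D$ lies on a rational curve of degree $e$ and on none of smaller positive degree. Fix such a point. Embed $Y$ as a projectively normal variety by $L^c$, in such a way that $x=[1:\cdots:1]$. (For $\CP^n$ take $c=1$.) A morphism $g$ of degree $e$ with $g(\infty)=x$ is then a tuple of monic polynomials of degree $ce$ without a common zero.

Let $\Mcal$ be an irreducible component of the variety of these morphisms. It is invariant under affine changes of the variable $t$, and $\dim\Mcal\ge\iota e$ by \cite[Theorem II.1.7]{Kollar}. Let $\overline\Mcal$ be its closure in the affine space of monic tuples. Rescaling $t$ shows that $\overline\Mcal$ contains $o=t^{ce}(1,\ldots,1)$.

We claim that every $g\in\overline\Mcal\setminus\Mcal$ has the form $(t-t_*)^{ce}(1,\ldots,1)$. Removing the common factor of $g$ leaves a morphism through $x$ of degree less than $e$, which must be constant. So $g=H(t)(1,\ldots,1)$ for a monic polynomial $H$. Choose a smooth pointed curve $(A,0)$ mapping to $\overline\Mcal$, with $0\mapsto g$ and $A\setminus\{0\}$ going into $\Mcal$. The resulting rational map $A\times\CP^1\dashrightarrow Y$ is indeterminate exactly at the roots of $H$ in the fibre over $0$. Resolve it by blowing up. The strict transform of that fibre is contracted to $x$. Over each root lies a connected union of rational curves which meets the strict transform and is not contracted to a point. It therefore contains a curve whose image is nonconstant and passes through $x$, and which thus has degree at least $e$. The whole fibre has degree $e$, so $H$ has only one root. This proves the claim.

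Let $\widetilde Q_j$ be a homogeneous polynomial cutting out $cD_j$ on $Y$, with $\widetilde Q_j(1,\ldots,1)=1$. For $g\in\Mcal$ we have $\widetilde Q_j(g(t))=P_{j,g}(t)^c$, where $P_{j,g}$ is the monic polynomial of degree $ed_j$ with divisor $g^*D_j$. The coefficients of a monic $c$-th root are polynomials in those of its power. So $P_{j,g}$ and this identity extend to $\overline\Mcal$.

On $\overline\Mcal\times\C$, with points $(g,t_1)$, impose the conditions
\begin{equation}\label{eq:divides}
 t^{\alpha_j}(t-t_1)^{\beta_j}\ \text{ divides }\ P_{j,g}(t)\quad\text{for all } j.
\end{equation}
Setting the remainders equal to zero gives $\iota e$ polynomial equations. They hold at $(o,0)$, since $\alpha_j+\beta_j\le ed_j$. As $\dim(\overline\Mcal\times\C)\ge\iota e+1$, there is a second solution. If a solution has $g\notin\Mcal$, then $P_{j,g}=(t-t_*)^{ed_j}$ by the claim. Since $\alpha\neq0$ and $\beta\ne0$, this forces $t_*=t_1=0$, so the solution is $(o,0)$. Hence \eqref{eq:divides} has a solution with $g\in\Mcal$.

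Now let $x$ vary. Consider the variety of pairs $(g,t_1)$, where $g$ has degree $e$, $g(\infty)\notin D$, $t_1\in\C$, and $g^*D_j\ge\alpha_j[0]+\beta_j[t_1]$ for all $j$. We have shown that some irreducible component $\Zcal$ dominates $Y$ under the map $(g,t_1)\mapsto g(\infty)$.

Suppose that $t_1\equiv0$ on $\Zcal$, and choose $\Phi$ in this family as in \eqref{eq:Jac}. Near the image of $t=0$, the equations of the $D_j$ with $\alpha_j+\beta_j>0$ form part of a coordinate system. Their pullbacks by $\Phi$ have the form $t^{\alpha_j+\beta_j}v_j$, with differentials
\[
 t^{\alpha_j+\beta_j}\bigl((\alpha_j+\beta_j)v_j\,dt/t+dv_j\bigr).
\]
The form $dt/t$ can occur only once in a wedge product. So the Jacobian of $\Phi$ is divisible by $t^{\iota e-1}$, which contradicts \eqref{eq:Jac}.

Thus $t_1\not\equiv0$ on $\Zcal$. Near a general point of $Y$, the map $\Zcal\to Y$ therefore has a holomorphic section $x\mapsto(g_x,t_1(x))$ with $t_1(x)\ne0$. Put $\gamma(t,x)=g_x\bigl(t_1(x)t/(t-1)\bigr)$.
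\end{proof}

From now on we assume condition (b) of Theorem~\ref{th:main}. Choose $d_0\ge\iota$ with $d_0L$ very ample. By Bertini's theorem, a very general $D_0\in|d_0L|$ can be added to our sequence without destroying normal crossings. Put $\theta_0=0$ and choose $\delta_0\in[0,1]$ so that
\begin{equation}\label{eq:full}
 \sum_{j\ge0}d_j(\delta_j+\theta_j)=\iota .
\end{equation}
If the sequence is finite, ranges of $j$ are understood to stop at its last term.

\begin{lemma}\label{lem:models}
For every $s\ge1$ there exist an integer $q\ge3$ and a nonempty Zariski open set $Y^\circ\subset Y\setminus(D_0\cup\cdots\cup D_{s+1})$, together with numbers $c_l\in(0,1]$ and integers $e_l\ge1$ and $a^0_{lj},a^\infty_{lj},k^+_{lj},k^-_{lj}\ge0$ $(1\le l\le q,\ 0\le j\le s+1)$, with the following properties.
\begin{itemize}
\item[\rm(i)] Every point of $Y^\circ$ has a neighbourhood $U$ and holomorphic families $\Gamma_l\colon\CP^1\times U\to Y$ of curves of degree $e_l$ such that $\Gamma_l(1,x)=x$ and
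\[
 \Gamma_l(\cdot,x)^*D_j\ge a^0_{lj}[0]+a^\infty_{lj}[\infty]+k^+_{lj}[3]+k^-_{lj}[-3].
\]
\item[\rm(ii)] We have $\sum_lc_le_l=1$, and for $0\le j\le s+1$,
\[
 \sum_lc_l(a^0_{lj}+a^\infty_{lj})\ge d_j\delta_j,\qquad
 \sum_l\sum_\pm c_l(k^\pm_{lj}-1)^+\ge\Bigl(1-\frac1{s+2}\Bigr)d_j\theta_j .
\]
\end{itemize}
If all $\theta_j$ vanish, then so do all $k^\pm_{lj}$.
\end{lemma}

\begin{proof}
Consider the polytope of pairs $(\xi,\zeta)$ of nonnegative vectors, indexed by $0\le j\le s+1$, with
\[
 \xi_j+\zeta_j\le ed_j,\qquad \sum_j(\xi_j+\zeta_j)=\iota e .
\]
At a vertex, $\xi_j\zeta_j=0$ for each $j$, and at most one of the sums $\xi_j+\zeta_j$ lies strictly between $0$ and $ed_j$. Hence the vertices are integral.

The polytope contains the point with $(\xi_j,\zeta_j)=ed_j(\delta_j,\theta_j)$ for $j\ge1$, with $\zeta_0=0$, and with $\xi_0$ determined by the sum. By \eqref{eq:full} we have $ed_0\delta_0\le\xi_0\le \iota e\le ed_0$. Write this point as a convex combination of vertices $(\xi^l,\zeta^l)$ with coefficients $b_l>0$. Repeat a vertex if necessary, so that $q\ge3$.

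To each vertex we assign nonzero integral vectors $\alpha,\beta\ge0$ and two points $t_0,t_\infty\in\CP^1$.
\begin{itemize}
\item If $\xi^l\neq0$ and $\zeta^l\ne0$, take $\alpha=\xi^l$, $\beta=\zeta^l$ and $(t_0,t_\infty)=(0,3)$.
\item If $\zeta^l=0$, split $\xi^l=\alpha+\beta$ and take $(t_0,t_\infty)=(0,\infty)$.
\item If $\xi^l=0$, split $\zeta^l=\alpha+\beta$ and take $(t_0,t_\infty)=(-3,3)$.
\end{itemize}
The splittings exist because $\iota e\ge2$. Let $\gamma$ be given by Lemma~\ref{lem:contact}, and let $\mu$ be the M\"obius map sending $t_0,1,t_\infty$ to $0,1,\infty$. With $k=s+2$ put
\[
 \Gamma_l(t,x)=\gamma(\mu(t)^k,x),\qquad e_l=ke,\qquad c_l=b_l/(ke).
\]
The pullback of $D_j$ is at least $k\alpha_j[t_0]+k\beta_j[t_\infty]$. This defines the integers in (i), with $a^0_{lj}+a^\infty_{lj}=k\xi^l_j$ and $k^+_{lj}+k^-_{lj}=k\zeta^l_j$. Since $(ka-1)^+\ge(k-1)a$ for every integer $a\ge0$, (ii) follows. If all $\theta_j$ vanish, then every $\zeta^l$ is zero.
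\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We keep the notation of the previous section. The induction is governed by the following condition.

\begin{definition}
A map $F$ of rank $n$ into $X_I$ satisfies {\em condition $(P_s)$ at the radius $r\ge1$} if, for all $0\le j\le s$,
\begin{align*}
 m_j(r,F)&>(1-1/s)\,d_j\delta_j\,T(r,F)-1,\\
 \Theta_j(r,F)&>(1-1/s)\,d_j\theta_j\,T(r,F)-1 .
\end{align*}
\end{definition}

Condition $(P_{s+1})$ implies $(P_s)$, and both hold automatically at $r=1$. By Lemma~\ref{lem:lsc}, satisfying $(P_s)$ on a compact interval in $[1,R]$ is an open condition for uniform convergence on $B_R$.

\begin{proposition}\label{prop:step}
For every $s\ge1$ there is a number $\rho_s>1$ with the following property. Let $R\ge1$ and $R'=\rho_sR$, and assume that $j(i)\le s+1$ for all $i\in I$. Let $F_0$ be a holomorphic map of rank $n$ from a neighbourhood of $B_R$ to $X_I$ which satisfies $(P_s)$ at $R$.

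Then there is a set $I'\supset I$, again with $j(i)\le s+1$, such that $F_0$ is a uniform limit on $B_R$ of holomorphic maps $F'$ of rank $n$ from a neighbourhood of $B_{R'}$ to $X_{I'}$ satisfying
\[
 (P_s)\ \text{on } [R,R'],\qquad (P_{s+1})\ \text{at } R',\qquad T(R',F')>R'.
\]
\end{proposition}

\begin{proof}
Take the data of Lemma~\ref{lem:models} and choose $\rho_s>1$ with $\rho_s\cos(\pi/q)<1$. Choose $R_1>R'$ with $R_1\cos(\pi/q)<R$, and use the notation of Sect.~\ref{sec:gluing}.

Let $f_0$ be the map to $Y$ determined by $F_0$. It has rank $n$, so $f_0^{-1}(Y\setminus Y^\circ)$ is a proper analytic subset near $B_R$, and it is nowhere dense in the sphere $|Z|=R$. After a unitary change of coordinates we may assume that $f_0(Z_l)\in Y^\circ$ for all $l$. Let $\Gamma_l$ be the $l$-th family of Lemma~\ref{lem:models} at the point $f_0(Z_l)$, defined over a coordinate ball $U_l$.

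Form $I'$ by adding one new index $i$ for each triple $(l,j,\pm)$ with $k^\pm_{lj}\ge2$. We set $j(i)=j$, $k_i=k^\pm_{lj}$ and $t_i=\pm3$, and we say that $i$ belongs to $l$.

\smallskip
{\em Lifting the curves to $X_{I'}$.}
The bundle $\Gamma_l^*L^{-1}$ on $\CP^1\times U_l$ is isomorphic to the pullback of $\mathcal O(-e_l)$. So $\Gamma_l$ has a holomorphic lift $\wh\Gamma_l\colon\C\times\pi^{-1}(U_l)\to\wh Y$ with $\wh\Gamma_l(1,y)=y$ and
\[
 \log|\wh\Gamma_l(t,y)|=e_l\log^+|t|+O(1),
\]
locally uniformly in $y$.

The functions $Q_j$ $(j\le s+1)$, and hence all $h_i$, are nonzero at $F_0(Z_l)$. Choose a small relatively compact neighbourhood $W_l\subset X_{I'}$ of this point, on whose closure they have no zeros. For $v\in\C$ and $x=(y,h,u)\in W_l$ define
\[
 G_l(v,x)=\bigl(\wh\Gamma_l(e^v,y),h',u'\bigr),\qquad
 h_i'=\begin{cases}h_i\,\dfrac{e^v-t_i}{1-t_i}&\text{if $i$ belongs to $l$},\\[2mm] h_i&\text{otherwise},\end{cases}
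\]
where $u'$ is determined by the equations of $X_{I'}$. The contact conditions at $\pm3$ show that $u'$ is holomorphic. Thus $G_l\colon\C\times W_l\to X_{I'}$ is holomorphic, and $G_l(0,x)=x$.

Regard $\log|y|$ and $\lambda_j$ as functions on $X_{I'}$. On $\C\times W_l$ we have
\begin{gather}
 \bigl|\log|y|(G_l(v,x))-\log|y|(x)-e_l(\re v)^+\bigr|\le C\min\{1,|v|\},\label{eq:G1}\\
 \lambda_j(G_l(v,x))\ge\lambda_j(x)+a^0_{lj}(\re v)^-+a^\infty_{lj}(\re v)^+-C\min\{1,|v|\}.\label{eq:G2}
\end{gather}
Indeed, with the error $C$ these follow from the growth of $\wh\Gamma_l$ and from the contact conditions at $0$ and $\infty$. For small $v$ the error is $O(|v|)$, by smoothness. In the same way,
\begin{equation}\label{eq:G3}
 \log\Bigl|\frac{e^v-t_i}{1-t_i}\Bigr|\ge(\re v)^+-C\min\{1,|v|\}-g_i(v),
\end{equation}
where $g_i(v)=\log^+(1/|e^v-t_i|)$. The function $g_i$ is locally integrable, periodic in the imaginary direction, and supported in the strip $\log2\le\re v\le\log4$. Therefore
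\begin{equation}\label{eq:gint}
 \int_\C g_i(v)\,|v|^{-2}\,dA(v)<\infty .
\end{equation}

\smallskip
{\em Approximation and gluing.}
By Lemmas~\ref{lem:Oka} and~\ref{lem:approx} there is an entire map $F\colon\C^p\to X_I\subset X_{I'}$, as close to $F_0$ on $B_R$ as we wish, with $F(C_l(R))\subset W_l$. We choose it so that it has rank $n$ and satisfies $(P_s)$ at $R$. From now on $F$ is fixed. Note that $h_i\circ F\equiv1$ for the new indices $i$.

Apply Lemma~\ref{lem:glue} in $X_{I'}$, with the constants $c_l$ of Lemma~\ref{lem:models}, and put $v_l=\chi_l\varphi_{l,\nu}$. We have $|v_l|\le1/\nu$ on $B_R$, so $F_\nu\to F$ uniformly on $B_R$. We shall show that $F'=F_\nu$ has the required properties for large $\nu$. Below, $C$ denotes constants independent of $\nu$ and $r$, and $o(1)$ tends to zero as $\nu\to\infty$, uniformly for $r\in[R,R']$.

\smallskip
{\em The estimates.}
Put
\[
 \varphi_\nu(z)=\nu^{-1}e^{\nu(z-R)},\qquad
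 \tau_\nu(r)=M\bigl(r,(\re\varphi_\nu)^+\bigr),\qquad
 A(r)=\sigma_r\{\re z>R\}.
\]
The function $A$ is continuous, and $A(R)=0$. Since $(\re\varphi_\nu)^+$ is subharmonic, $\tau_\nu$ is nondecreasing. For $R<a<r$ the Poisson formula bounds $\varphi_\nu(a)$ by a multiple of $\tau_\nu(r)$ which is independent of $\nu$. Hence
\begin{equation}\label{eq:tau}
 \tau_\nu(r)\to\infty\quad\text{for every } r>R.
\end{equation}

The mean value property gives $M(r,\re\varphi_\nu)=\varphi_\nu(0)=o(1)$. Moreover, $|v_l-\varphi_{l,\nu}|\le e^{-\nu\eta}$ on $P$, and $|v_l|\le1/\nu$ off $C_l(R)$. By rotation invariance it follows that
\begin{equation}\label{eq:means}
 M\bigl(r,(\re v_l)^\pm\bigr)=c_l\tau_\nu(r)+o(1),\qquad
 M\bigl(r,\min\{1,|v_l|\}\bigr)\le A(r)+o(1).
\end{equation}

Insert $v=v_l$ and $x=E_\nu$ in \eqref{eq:G1} and integrate over spheres. Since $E_\nu\to F$ uniformly and $\sum c_le_l=1$, we obtain
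\begin{equation}\label{eq:T}
 \bigl|T(r,F_\nu)-T(r,F)-\tau_\nu(r)\bigr|\le CA(r)+o(1).
\end{equation}
The truncations $\min\{\lambda_j,K\}$ are continuous. By Dini's theorem, their means along $F$ converge to $m_j(r,F)$ uniformly in $r$ as $K\to\infty$. Hence $M(r,\lambda_j\circ E_\nu)\ge m_j(r,F)-o(1)$. Now \eqref{eq:G2}, \eqref{eq:means} and Lemma~\ref{lem:models}(ii) give, for $j\le s+1$,
\begin{equation}\label{eq:m}
 m_j(r,F_\nu)\ge m_j(r,F)+d_j\delta_j\tau_\nu(r)-CA(r)-o(1).
\end{equation}

We turn to $\Theta_j$. If $i\in I$, no $G_l$ changes $h_i$. So the holomorphic functions $h_i\circ F_\nu=h_i\circ E_\nu$ converge to $h_i\circ F$ uniformly on $\mathring P$, and their counting functions converge uniformly on $[R,R']$.

If $i$ is new and belongs to $l$, then on $\mathring P$
\[
 h_i\circ F_\nu=(h_i\circ E_\nu)\,\frac{e^{v_l}-t_i}{1-t_i},\qquad h_i\circ E_\nu\to1\ \text{ uniformly}.
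\]
For large $\nu$ we have $g_i(v_l)=g_i(\varphi_{l,\nu})$ on $P$, because $g_i$ vanishes near $0$. Since $p\ge2$, the projection of $\sigma_r$ to the $z$-plane has density at most $(p-1)/\pi$. The function $\varphi_{l,\nu}$ takes each value at most $C\nu$ times on $|z|\le R_1$, and $|\varphi_{l,\nu}'|=\nu|\varphi_{l,\nu}|$. A change of variables and \eqref{eq:gint} give
\[
 M(r,g_i(v_l))\le C\int_{|z|\le R_1}g_i(\varphi_{l,\nu})\,dA
 \le C\nu\int_\C\frac{g_i(v)}{\nu^2|v|^2}\,dA(v)=o(1).
\]
By \eqref{eq:G3} and \eqref{eq:means}, $N(r,h_i\circ F_\nu)\ge c_l\tau_\nu(r)-CA(r)-o(1)$. Summing over $i$ and using Lemma~\ref{lem:models}(ii), we find that for $j\le s+1$,
\begin{equation}\label{eq:Th}
 \Theta_j(r,F_\nu)\ge\Theta_j(r,F)+\Bigl(1-\frac1{s+2}\Bigr)d_j\theta_j\tau_\nu(r)-CA(r)-o(1).
\end{equation}

\smallskip
{\em Conclusion.}
Each inequality in $(P_s)$ or $(P_{s+1})$ reads $\Lambda>-1$, where $\Lambda$ is $m_j-\kappa T$ or $\Theta_j-\kappa T$ for some $\kappa\ge0$. If $\kappa=0$ there is nothing to prove. If $\kappa>0$, then $\kappa$ is strictly smaller than the coefficient of $\tau_\nu$ in \eqref{eq:m} or \eqref{eq:Th}, respectively. Together with \eqref{eq:T} this yields a constant $c>0$ such that
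\begin{equation}\label{eq:Lambda}
 \Lambda(r,F_\nu)\ge\Lambda(r,F)-CA(r)+c\,\tau_\nu(r)-o(1).
\end{equation}
The function $\Lambda(r,F)-CA(r)$ is continuous on $[R,R']$ and does not depend on $\nu$. For an inequality in $(P_s)$, it exceeds $-1$ at $r=R$, and hence on an interval $[R,R'']$ with $R<R''<R'$. On that interval \eqref{eq:Lambda} gives $\Lambda(r,F_\nu)>-1$ for large $\nu$. On $[R'',R']$ the same holds because $\tau_\nu(r)\ge\tau_\nu(R'')\to\infty$. Finally, $\tau_\nu(R')\to\infty$ gives $(P_{s+1})$ at $R'$, and by \eqref{eq:T} also $T(R',F_\nu)>R'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The implication (a)$\Rightarrow$(b) consists of the first main theorem and \eqref{eq:CG}.

Assume (b). Rescaling $\C^p$ does not change deficiencies or ramification indices, so we may assume that the given ball is $B_1$. Start with any holomorphic map of rank $n$ from a neighbourhood of $B_1$ to $Y$; if none is prescribed, take a submersion into a coordinate chart. Lift it to a map $F_0$ into $\wh Y=X_\varnothing$.

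Choose integers $s_0=1$ and $s_{\mu+1}\in\{s_\mu,s_\mu+1\}$, and radii $r_0=1$ and $r_{\mu+1}=\rho_{s_\mu}r_\mu$, so that $s_\mu\to\infty$ and $r_\mu\to\infty$. For instance, keep each value of $s$ until the radius has doubled. Proposition~\ref{prop:step} gives, by induction, sets $\varnothing=I_0\subset I_1\subset\cdots$ and holomorphic maps $F_\mu$ of rank $n$ from neighbourhoods of $B_{r_\mu}$ to $X_{I_\mu}$. The map $F_{\mu+1}$ satisfies $(P_{s_{\mu+1}})$ at $r_{\mu+1}$, and
\begin{equation}\label{eq:final}
 (P_{s_\mu})\ \text{on } [r_\mu,r_{\mu+1}],\qquad T(r_{\mu+1},F_{\mu+1})>r_{\mu+1}.
\end{equation}
These conditions and the rank condition are open for uniform convergence on $B_{r_{\mu+1}}$.

Fix complete metrics on the manifolds $X_{I_\mu}$. At each step the approximation is arbitrarily good, and it has to respect only finitely many earlier requirements. We can therefore arrange that, for every $\mu$, the projections to $X_{I_{\mu+1}}$ of the later maps converge locally uniformly on $\C^p$ to a map of rank $n$ which still satisfies \eqref{eq:final}. All these limits determine the same holomorphic map $f\colon\C^p\to Y$. It has rank $n$, and it is as close on $B_1$ to the initial map as we wish. Since $T_f$ is convex in $\log r$, \eqref{eq:final} shows that $T_f(r)/\log r\to\infty$.

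By \eqref{eq:Theta} and \eqref{eq:final}, for $r\in[r_\mu,r_{\mu+1}]$ and $j\le s_\mu$ we have
\begin{align*}
 m_f(r,D_j)&>(1-1/s_\mu)\,d_j\delta_j\,T_f(r)-1,\\
 N_f(r,D_j)-\overline N_f(r,D_j)&>(1-1/s_\mu)\,d_j\theta_j\,T_f(r)-1 .
\end{align*}
These intervals cover $[1,\infty)$. Hence $\delta_f(D_j)\ge\delta_j$ and $\theta_f(D_j)\ge\theta_j$ for all $j\ge0$. The defect relation \eqref{eq:CG} for $D_0,D_1,\ldots$, together with \eqref{eq:full}, gives
\[
 \iota=\sum_{j\ge0}d_j(\delta_j+\theta_j)\le\sum_{j\ge0}d_j\bigl(\delta_f(D_j)+\theta_f(D_j)\bigr)\le\iota .
\]
So all these inequalities are equalities, and $f$ satisfies (a).
\end{proof}

If $Y=\CP^n$ and all $\theta_j$ vanish, then every $I_\mu$ is empty. The only Oka manifold used is then the homogeneous manifold $\C^{n+1}\setminus\{0\}$, so Theorem~\ref{th:ADGWX} is not needed. This case contains Corollary~\ref{cor:one}.

\section{A remark on growth}\label{sec:remark}

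The proof gives no upper bound for $T_f$, since $\nu$ is chosen after the approximation in each step. In one variable, bounds on the growth do restrict the deficiencies: A.~Weitsman \cite{Weitsman} showed that $\sum_a\delta_f(a)^{1/3}<\infty$ for meromorphic functions of finite lower order. We do not know which of the data in Theorem~\ref{th:main} are realised by maps of finite order. We also make no claim about the deficiencies of hypersurfaces outside the given sequence.

\begin{thebibliography}{99}

\bibitem{AM} Y.~Aihara and S.~Mori. Deficiencies of meromorphic mappings for hypersurfaces. {\em J. Math. Soc. Japan}, 57:233--258, 2005.

\bibitem{ADGWX} S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang, and S.-Y.~Xie. A local approximation characterization of Oka manifolds. Preprint, arXiv:2610.10475, 2026.

\bibitem{BL} G.~T.~Buzzard and S.~S.~Y.~Lu. Algebraic surfaces holomorphically dominable by $\C^2$. {\em Invent. Math.}, 139:617--659, 2000.

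\bibitem{CG} J.~Carlson and P.~Griffiths. A defect relation for equidimensional holomorphic mappings between algebraic varieties. {\em Ann. of Math. (2)}, 95:557--584, 1972.

\bibitem{Drasin} D.~Drasin. The inverse problem of the Nevanlinna theory. {\em Acta Math.}, 138:83--151, 1977.

\bibitem{Fbook} F.~Forstneri\v c. {\em Stein manifolds and holomorphic mappings}, 2nd ed. Springer, Cham, 2017.

\bibitem{F19} F.~Forstneri\v c. Mergelyan's and Arakelian's theorems for manifold-valued maps. {\em Mosc. Math. J.}, 19:465--484, 2019.

\bibitem{FH} W.~H.~J.~Fuchs and W.~K.~Hayman. An entire function with assigned deficiencies. In {\em Studies in mathematical analysis and related topics}, pages 117--125. Stanford Univ. Press, 1962.

\bibitem{GK} P.~Griffiths and J.~King. Nevanlinna theory and holomorphic mappings between algebraic varieties. {\em Acta Math.}, 130:145--220, 1973.

\bibitem{Kollar} J.~Koll\'ar. {\em Rational curves on algebraic varieties}. Springer, Berlin, 1996.

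\bibitem{NW} J.~Noguchi and J.~Winkelmann. {\em Nevanlinna theory in several complex variables and Diophantine approximation}. Springer, Tokyo, 2014.

\bibitem{OAI} OpenAI. Every complex K3 surface is Oka. Preprint, github.com/openai/math, 2026.

\bibitem{RR} J.-P.~Rosay and W.~Rudin. Arakelian's approximation theorem. {\em Amer. Math. Monthly}, 96:432--434, 1989.

\bibitem{Sakai} F.~Sakai. Degeneracy of holomorphic maps with ramification. {\em Invent. Math.}, 26:213--229, 1974.

\bibitem{Siu} Y.-T.~Siu. Every Stein subvariety admits a Stein neighborhood. {\em Invent. Math.}, 38:89--100, 1976.

\bibitem{Weitsman} A.~Weitsman. A theorem on Nevanlinna deficiencies. {\em Acta Math.}, 128:41--52, 1972.

\end{thebibliography}

\end{document}
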